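\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\bbr{{\mathbb R}}
\def\bbz{{\mathbb Z}}
\def\bbc{{\mathbb C}}
\def\bbt{{\mathbb T}}
\def\E{{\mathbb E}}
\def\Ma{\mathfrak M_{n,m}}
\def\p{\mathcal P_m}
\def\D{\mathcal D}
\def\M{\mathcal M}
\def\B{\mathcal B}
\def\one{\mathbf 1}
\def\tr{\operatorname{tr}}
\def\osc{\operatorname{osc}}
\def\dist{\operatorname{dist}}
\def\intl{\int\limits}
\def\a{\alpha}
\def\g{\gamma}
\def\e{\varepsilon}
\def\lam{\lambda}
\def\Lam{\Lambda}
\def\Del{\Delta}
\def\del{\delta}
\def\om{\omega}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Gauss-Weierstrass integrals]{Gauss-Weierstrass integrals and the Szemer\'edi-Trotter exponent in the space of rectangular matrices}
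\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study almost everywhere convergence of the Gauss-Weierstrass integrals $W_tf$ on the space of $n\times m$ real matrices, where $t$ is a positive definite $m\times m$ matrix and $m\ge 2$. Unrestricted convergence as $t\to0$ fails even for bounded $f$, which answers a question of B. Rubin. The main result is the construction of a sequence $t_j\to 0$ such that $W_{t_j}f\to f$ almost everywhere for all $f\in L^p$ if and only if $p>3/2$. At the critical exponent, convergence holds in the Lorentz space $L^{3/2,1}$ and in no larger space $L^{3/2,\sigma}$. The same construction gives a translation invariant density basis of rectangles in the plane which has halo function comparable to $u^{3/2}$ and does not differentiate $L^{3/2}$. Thus, without dilation invariance, both the dichotomy for convex bases and the halo conjecture are false. The proof rests on an inequality of Szemer\'edi-Trotter type for measurable sets, with no logarithmic loss.
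\end{abstract}

\maketitle

\centerline{Contents}
\medskip

1. Introduction.

2. Preliminaries.

3. An incidence inequality.

4. Averages over segments of widely different lengths.

5. Gauss-Weierstrass integrals.

6. Differentiation bases and the halo function.

\section{Introduction}

Real-variable analysis on $\bbr^n$ starts from the fact that a function is almost everywhere the limit of its averages over small balls. On the space $\Ma$ of $n\times m$ real matrices, the natural radius of a ball belongs to the cone $\p$ of positive definite $m\times m$ matrices, and it can approach zero in many essentially different ways. This paper examines the effect of this freedom on pointwise convergence. It turns out that the admissible class of functions can be determined by the combinatorial geometry of points and lines.

For $z\in\Ma$ and $t\in\p$, the heat kernel and the Gauss-Weierstrass integral are
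\be\label{heat}
h_t(z)=(4\pi)^{-nm/2}\det(t)^{-n/2}\exp(-\tr(t^{-1}z'z)/4),\quad W_tf=h_t*f,
\ee
where $z'$ is the transpose of $z$. B. Rubin \cite{Ru} used $W_t$ to express Riesz potentials on $\Ma$ through G{\aa}rding-Gindikin fractional integrals. In this approach, the last step in the inversion of the potentials, and hence of the matrix Radon transform, is the relation
\be\label{lim}
\lim_{t\to0}(W_tf)(z)=f(z).
\ee
He proved (\ref{lim}) in the $L^p$-norm. He also asked whether it is true almost everywhere, and whether the Hardy-Littlewood maximal theory extends to the matrix parameter \cite[Remark 5.5]{Ru}.

If $m\ge2$ and $t$ ranges over the whole cone, the answer is negative, even for characteristic functions. This follows quickly from the existence of Nikodym sets; see Theorem \ref{nik}. The substantial question is what happens when $t$ is confined to a subset of $\p$. For $n=1$ the level sets of the kernels $h_t$ are arbitrary ellipsoids, and we meet the classical problem of differentiation of integrals with respect to translation invariant families of convex sets in $\bbr^m$ \cite{Gu}.

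Two kinds of behavior are familiar here. Some families differentiate $L^p$ for all $p>1$. This is so for nested convex sets, for rectangles parallel to the axes \cite{JMZ}, and for rectangles with lacunary directions of finite order \cite{NSW}, \cite{SS}, \cite{PR}. Other families allow constructions of Kakeya type and admit no $L^p$ maximal inequality with $p<\infty$. For {\it dilation invariant} families in the plane there is no third possibility. This dichotomy is due to M. Bateman \cite{Ba} for directional maximal operators, and to P. Hagelstein and A. Stokolos \cite{HS} for general convex sets. Families which are only translation invariant were studied by A. Gauvan \cite{Gau}. As far as we know, no translation invariant family of convex sets, in any dimension, has been shown to have a critical exponent strictly between $1$ and $\infty$.

Our main result (Theorems \ref{pos} and \ref{neg}) provides such a family and describes its behavior at the critical exponent exactly. {\it For all $n\ge1$ and $m\ge2$ there is a sequence $t_j\to0$ in $\p$ such that
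\be\label{i1}
\big\|\sup_j|W_{t_j}f|\big\|_{L^{3/2,\infty}}\le C\,\|f\|_{L^{3/2,1}},
\ee
while for some non-negative $f$ belonging to $L^1$ and to all $L^{3/2,\sigma}$, $\sigma>1$,
\be\label{i2}
\limsup_{j\to\infty}\,(W_{t_j}f)(z)=\infty\quad\text{for almost all } z\in\Ma .
\ee
In particular, $W_{t_j}f\to f$ almost everywhere for every $f\in L^p(\Ma)$ if and only if $p>3/2$.}

The difference between (\ref{i1}) and (\ref{i2}) has a consequence for the halo problem. The halo function $\Phi(u)$ of a differentiation basis measures the size of its maximal operator on characteristic functions. The halo conjecture asserts that a density basis differentiates every $f$ for which $\Phi(|f|)$ is integrable; see \cite{Gu}, \cite{So}. In Theorem \ref{halo} we obtain a translation invariant density basis of {\it rectangles in the plane} for which
\be\label{i3}
c\,u^{3/2}\le\Phi(u)\le C\,u^{3/2},\qquad u>1,
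\ee
and which does not differentiate $L^1\cap L^{3/2}$. So the conjecture is false for translation invariant bases, even convex ones. Its classical form, in which the basis is also dilation invariant, is not decided here.

Let us explain the origin of the number $3/2$. We use thin parallelograms with slopes $1,2,\dots,N$, whose lengths grow extremely fast with the slope. The disparity of the lengths rules out constructions of Kakeya type. It has no effect on periodic functions, for which a long segment acts as a closed geodesic of a torus. What remains is an incidence problem. By the theorem of E. Szemer\'edi and W. Trotter \cite{ST}, the number of points lying on $r\ge2$ out of $L$ given lines is $O(L^2/r^3+L/r)$. This is a weak $L^3$ estimate, and $3/2$ is the conjugate exponent.

We need a version of that theorem for arbitrary measurable unions of lines (Theorem \ref{inc}). The closest earlier result is the incidence estimate for well spaced tubes by L. Guth, N. Solomon, and H. Wang \cite{GSW}. It loses a factor $\del^{-\e}$, $\del$ being the width of the tubes, whereas (\ref{i1}) allows no loss at all. As in \cite{GSW}, we separate high and low frequencies and use orthogonality of sectors. Inside a sector we count intersections of pairs, as in \cite{Co}. Two more tools make the estimate lossless. One is the selection of disjoint annuli, due to N. Korevaar \cite{Ko} and to A. Grigor'yan, Yu. Netrusov, and S.-T. Yau \cite{GNY}. The other is J. Bourgain's method \cite{Bo} of correcting a function by means of the Calder\'on-Zygmund decomposition. We pass from one scale to many by a stopping time argument in the style of \cite{Bu} and \cite{Gar}, the scales being chosen by the energy increment method. The example behind (\ref{i2}) is a continuous form of the standard lattice configuration of points and lines; cf. \cite{El}.

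Section 2 collects notation and auxiliary facts. The incidence inequality is proved in Section 3, and the maximal inequality for $N$ directions in Section 4. Sections 5 and 6 contain the results on Gauss-Weierstrass integrals and on differentiation bases. Open problems are listed in Remark \ref{open}.

\section{Preliminaries}

\subsection{Notation and Lorentz spaces}
We write $|F|$ for the Lebesgue measure of a set $F$, $\one_F$ for its characteristic function, and $|z|_\infty$ for the largest absolute value of the entries of $z$. The letters $C$ and $c$ denote positive constants depending only on $n$ and $m$. Constants $C_N$ may also depend on the integer $N$. For $s>0$, let $\D(s)$ be the partition of $\bbr^n$ into the cubes $s(j+[0,1)^n)$, $j\in\bbz^n$.

In Sections 2--4 we work with matrices having two columns. They are written as pairs $(x,y)\in\bbr^n\times\bbr^n$, and the dual variables are $(\xi,\eta)$.

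The Lorentz space $L^{p,\sigma}$, $1<p<\infty$, $1\le\sigma\le\infty$, is defined by the functional
\[
\|f\|_{p,\sigma}=\Big(\intl_0^\infty\big(s\,|\{|f|>s\}|^{1/p}\big)^\sigma\,\frac{ds}{s}\Big)^{1/\sigma},
\]
with the usual change for $\sigma=\infty$. This functional is equivalent to a complete norm, and $L^{p,p}=L^p$ \cite[Chapter V]{SW}. In particular, $\|f\|_{3/2,\infty}$ is equivalent to the norm
\be\label{kol}
\sup_{0<|U|<\infty}|U|^{-1/3}\intl_U|f| .
\ee

\subsection{Sectorial multipliers}
Fix a smooth non-increasing function $\theta$ on $[0,\infty)$ which equals $1$ on $[0,1]$ and $0$ on $[3/2,\infty)$. For $\a\in\bbr$ and $R>0$, let $\Pi_{\a,R}$ be the Fourier multiplier on $\bbr^{2n}$ with the symbol
\[
\theta\Big(\frac{|\xi+\a\eta|}{R\,|\eta|}\Big).
\]

\begin{lemma}\label{cz}
Let $f\in L^1\cap L^2$ and $\kappa>0$. There exist a decomposition $f=g+b$ and a set $\Omega$ such that
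\[
\|g\|_1\le\|f\|_1,\qquad \|g\|_2^2\le C\kappa\|f\|_1,\qquad |\Omega|\le C\kappa^{-1}\|f\|_1,
\]
\[
\intl_{\bbr^{2n}\setminus\Omega}|\Pi_{\a,R}\,b|\le C\|f\|_1 .
\]
The constant does not depend on $\a$ and $R$.
\end{lemma}

\begin{proof}
For $\a=0$, $R=1$, the symbol is homogeneous of degree $0$ and smooth away from the origin. In this case the statement is the Calder\'on-Zygmund decomposition at height $\kappa$, together with the usual estimate of the bad part \cite[Chapters II, III]{St2}. The general case follows by a linear change of variables, which multiplies both sides of each inequality by the same factor.
\end{proof}

For $\eta\ne0$ we put
\[
\zeta(\xi,\eta)=\frac{-\xi\cdot\eta+i\sqrt{|\xi|^2|\eta|^2-(\xi\cdot\eta)^2}}{|\eta|^2}\in\bbc .
\]
Then
\be\label{zeta}
|\zeta(\xi,\eta)-\a|=|\xi+\a\eta|/|\eta|\qquad\text{for all } \a\in\bbr,
\ee
so that the symbol of $\Pi_{\a,R}$ is $\theta(|\zeta-\a|/R)$.

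\subsection{Annuli}
By an annulus we mean a set
\[
A=\{\zeta\in\bbc:\ r\le|\zeta-\a|<R\},\qquad \a\in\bbr,\quad 0\le r<R<\infty ,
\]
and we write $2A=\{\zeta\in\bbc:\ r/2\le|\zeta-\a|<2R\}$.

\begin{lemma}\label{ann}
There is an absolute constant $c_0>0$ with the following property. For every finite non-atomic Borel measure $\nu$ on $\bbr$ and every integer $k\ge1$, there exist annuli $A_1,\dots,A_k$ such that $\nu(A_i\cap\bbr)\ge c_0\,\nu(\bbr)/k$ and the sets $2A_i$ are disjoint.
\end{lemma}

\begin{proof}
With ``the sets $2A_i\cap\bbr$ are disjoint'' as the conclusion, this is Theorem 1.1 of \cite{GNY} for the metric space $\bbr$. We check that disjointness on the line implies disjointness in the plane.

Suppose that $2A_i$ meets $2A_j$. Then a circle in $2A_i$ centered at $\a_i$ meets a circle in $2A_j$ centered at $\a_j$. The real diameter of each circle contains an endpoint of the real diameter of the other. Hence a real point of $2A_j$ lies in the hole $(\a_i-r_i/2,\a_i+r_i/2)$; in particular, $r_i>0$. The endpoints of the hole belong to $2A_i$, so the hole contains a whole component of $2A_j\cap\bbr$. The length of this component exceeds $3r_j/2$, and therefore $3r_j/2<r_i$. By symmetry, $3r_i/2<r_j$, a contradiction.
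\end{proof}

\section{An incidence inequality}

Let $N\ge2$ be an integer and $Q=(0,1)^n\times(0,N)^n$. For $a=1,\dots,N$, the map $(x,y)\to y-ax$ takes $Q$ onto the cube $V_a=(-a,N)^n$. Up to a null set, $V_a$ is a union of cubes from $\D(1)$.

\begin{theorem}\label{inc}
Let $\g_a:V_a\to[0,1]$, $a=1,\dots,N$, be measurable functions, extended by zero to $\bbr^n$. Suppose that
\[
\intl_J\g_a\le\del_a,\qquad \intl_J\g_a^2\le v_a\qquad\text{for all } J\in\D(1),
\]
and let $\mu\ge\sum_a\del_a$, $v\ge\sum_av_a$. Then the function $X(x,y)=\sum_a\g_a(y-ax)$ satisfies
\be\label{st}
\intl_FX\le C(1+\mu)|F|+C\,(\mu v|Q|)^{1/3}|F|^{2/3}
\ee
for every measurable $F\subset Q$. The constant $C$ depends only on $n$.
\end{theorem}

\begin{proof}
We may assume that $\mu$, $v$, and $|F|$ are positive. Fix two Schwartz functions $\psi$ and $\chi$ on $\bbr^n$. The first one is non-negative, $\psi\ge1$ on $[0,1]^n$, and its Fourier transform $\hat\psi$ is supported in the unit ball. The second one is real and even, and $\hat\chi(\eta)=1$ for $|\eta|\le2$. We denote
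\[
\g_a^\circ=\g_a-\g_a*\chi,\qquad \nu_a=\Big|\intl_F\g_a^\circ(y-ax)\,dxdy\Big|,\qquad I=\sum_a\nu_a .
\]
Clearly, $|\g_a*\chi|\le C\del_a$ and $|\g_a^\circ|\le C$. Hence
\be\label{low}
\intl_FX\le I+C\mu|F|,\qquad \nu_a\le C|F| .
\ee
In Steps 1--3 we prove that
\be\label{hi}
I\le C|F|+C(\mu^2|Q|)^{1/3}|F|^{2/3}.
\ee

STEP 1. {\it Choice of a sector.} Let $f=\one_F/\psi(x)$ on $F$ and $f=0$ elsewhere. Then $0\le f\le\one_F$ and
\[
\nu_a=|(G_a,f)|,\qquad G_a(x,y)=\psi(x)\g_a^\circ(y-ax).
\]
The Fourier transform of $G_a$ is $\hat\psi(\xi+a\eta)\hat\g_a(\eta)(1-\hat\chi(\eta))$. It vanishes unless $|\xi+a\eta|\le1$ and $|\eta|\ge2$. By (\ref{zeta}), it is supported in the set
\be\label{supp}
|\zeta(\xi,\eta)-a|\le1/2 .
\ee

Fix an integer $k\ge1$. We apply Lemma \ref{ann} to the measure which has density $\nu_a$ on $[a-1/2,a+1/2]$; its total mass is $I$. Let $\a_i,r_i,R_i$ be the parameters of $A_i$. We set
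\[
\tau_i=\{a:\ [a-1/2,a+1/2]\subset A_i\},\qquad P_i=\Pi_{\a_i,R_i}-\Pi_{\a_i,r_i/2},
\]
where the last operator is zero if $r_i=0$. The symbol of $P_i$ takes values in $[0,1]$ and vanishes when $\zeta\notin2A_i$. Hence $\sum_i\|P_if\|_2^2\le|F|$. The sets $\tau_i$ are disjoint. Consequently, for some $i$, which we now fix and omit from the notation,
\be\label{pig}
\sum_{a\in\tau}\del_a\le2\mu/k,\qquad \|Pf\|_2^2\le2|F|/k .
\ee
At most eight intervals $[a-1/2,a+1/2]$ meet $A$ without being contained in it. By (\ref{low}),
\be\label{sel}
c_0I/k\le\sum_{a\in\tau}\nu_a+C|F| .
\ee

STEP 2. {\it Correction of $f$.} We construct a function $\tilde f$ such that
\be\label{cor}
\|\tilde f\|_1\le C|F|,\qquad \|\tilde f\|_2^2\le C|F|/k,\qquad (G_a,\tilde f)=(G_a,f)\quad\forall a\in\tau .
\ee
Write $\Pi_1=\Pi_{\a,R}$ and $\Pi_2=\Pi_{\a,r/2}$. Let $f=g_l+b_l$ and $\Omega_l$, $l=1,2$, be given by Lemma \ref{cz} for $\Pi_l$ and $\kappa=1/k$. If $r=0$, all terms with the index $2$ are omitted. We put
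\be\label{two}
\tilde f=g_1+\Pi_1b_1-\Pi_2b_2=Pf+(g_1-\Pi_1g_1)+\Pi_2g_2 .
\ee
The second expression and (\ref{pig}) give the $L^2$ estimate. The set $\Omega=\Omega_1\cup\Omega_2$ has measure at most $Ck|F|$, so $\int_\Omega|\tilde f|\le C|F|$ by the Schwarz inequality. Outside $\Omega$, the $L^1$ estimate follows from the first expression in (\ref{two}).

If $\zeta\in A$, the symbols of $\Pi_1$ and $\Pi_2$ equal $1$ and $0$, respectively. Thus the Fourier transforms of $\tilde f$ and $f$ coincide for $\zeta\in A$. For $a\in\tau$, the disc $|\zeta-a|\le1/2$ lies in $A$, because its real diameter does and the center of $A$ is real. In view of (\ref{supp}), this completes the proof of (\ref{cor}).

STEP 3. {\it Intersections inside the sector.} Let $X_\tau=\sum_{a\in\tau}\g_a(y-ax)$, and let $f^\circ$ be the difference between $\tilde f$ and its convolution with $\chi$ in the $y$-variable. The function $f^\circ$ satisfies both norm estimates in (\ref{cor}), and
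\be\label{pair}
\sum_{a\in\tau}\nu_a\le\intl_{\bbr^{2n}}\psi X_\tau|f^\circ|\le C|F|+C(|F|/k)^{1/2}\,\|\psi\,(X_\tau-1)_+\|_2 .
\ee
Since $0\le\g_a\le1$, we have
\[
(X_\tau-1)_+^2\le(X_\tau^2-X_\tau)_+\le\sum_{a,b\in\tau,\ a\ne b}\g_a(y-ax)\g_b(y-bx).
\]
Let $a\ne b$. The integral of $\g_b(u+(a-b)x)$ in $x$ over a unit cube is the mean value of $\g_b$ over a cube of side $|a-b|\ge1$, and so does not exceed $2^n\del_b$. Setting $u=y-ax$, we obtain
\[
\intl_{\bbr^{2n}}\psi(x)^2\g_a(y-ax)\g_b(y-bx)\,dxdy\le C\del_b\|\g_a\|_1\le C\del_a\del_b|Q| .
\]
By (\ref{pig}), the last norm in (\ref{pair}) is at most $C\mu|Q|^{1/2}/k$. Now (\ref{sel}) yields
\[
I\le Ck|F|+C\mu\,(|Q||F|/k)^{1/2}.
\]
This holds for every $k\ge1$. Taking the least integer $k\ge(\mu^2|Q|/|F|)^{1/3}$, we get (\ref{hi}).

STEP 4. We write $\g_a=\int_0^1\one_{\{\g_a>s\}}\,ds$ and apply (\ref{hi}) to the functions $\one_{\{\g_a>s\}}$. By Chebyshev's inequality, $\mu$ can then be replaced by $\min(\mu/s,v/s^2)$. Since
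\[
\intl_0^\infty\min(\mu/s,v/s^2)^{2/3}\,ds=6(\mu v)^{1/3},
\]
integration in $s$ gives $I\le C|F|+C(\mu v|Q|)^{1/3}|F|^{2/3}$. It remains to use (\ref{low}).
\end{proof}

Taking for $F$ a level set of $X$, we obtain the following.

\begin{corollary}\label{lev}
There is a constant $C_1=C_1(n)$ such that, under the assumptions of Theorem \ref{inc},
\[
|\{(x,y)\in Q:\ X>C_1s\}|\le\mu v\,|Q|\,s^{-3}\qquad\text{for all } s\ge1+\mu .
\]
\end{corollary}

The next consequence is not needed later, but it shows the exponent $3/2$ in the simplest setting. For a function $f$ on $\bbt^2=\bbr^2/\bbz^2$, let $G^*f$ be the supremum of the mean values of $|f|$ over all closed geodesics through a given point.

\begin{corollary}\label{tor}
For $F\subset\bbt^2$ and $0<\lam<1$,
\[
|\{G^*\one_F>\lam\}|\le C\lam^{-3/2}|F| .
\]
\end{corollary}

\begin{proof}
It suffices to consider finitely many rational directions. A nonsingular integer matrix defines a measure preserving map of $\bbt^2$ which takes closed geodesics onto closed geodesics. Pulling back by a suitable such map, we may assume that the slopes are among $1,\dots,N$. We split the level set $U$ into disjoint sets $U_a$, on which the mean value of $\one_F$ in the direction $a$ exceeds $\lam$. Put $\g_a(u)=\int_0^1\one_{U_a}(x,u+ax)\,dx$. Theorem \ref{inc} with $n=1$ and $\mu=v=|U|\le1$, applied to the periodic extension of $F$, gives
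\[
\lam|U|\le C|F|+C|U|^{2/3}|F|^{2/3}\le C|F|+C|U|^{1/3}|F|^{2/3}.
\]
The result follows.
\end{proof}

By Lemma \ref{ex} below, $G^*$ is not of weak type $(3/2,3/2)$.

\section{Averages over segments of widely different lengths}

\subsection{Definitions}
We fix $N\ge2$. For $a\in\{1,\dots,N\}$ we use the coordinates $(x,u)$, $u=y-ax$, and introduce two averaging operators.

The operator $E_{a,L}$ averages in $x$ over the cubes of $\D(L)$, with $u$ fixed:
\[
(E_{a,L}f)(x,y)=\frac1{|I|}\intl_If(\tilde x,\,y+a(\tilde x-x))\,d\tilde x,\qquad x\in I\in\D(L).
\]
The operator $D_{a,s}$ averages in $u$ over the cubes of $\D(s)$, with $x$ fixed. These are commuting orthogonal projections in $L^2(\bbr^{2n})$. We call $g$ {\it $(a,L)$-invariant} if $E_{a,L}g=g$. This means that on each slab $I\times\bbr^n$, $I\in\D(L)$, it is a function of $y-ax$.

A {\it cell of size $\rho$} is a product $I\times J$ with $I\in\D(\rho)$ and $J\in\D(N\rho)$. Averaging over these cells is denoted by $\E_\rho$. After a translation and a dilation, the results of Section 3 apply to $(a,\rho)$-invariant functions on any such cell. The integrals over unit cubes in Theorem \ref{inc} then become the values of $D_{a,\rho}$ on the cell. For an $(a,\rho)$-invariant function $g$, we denote by $\osc_\rho g$ the function which is constant on each cell and equals there the essential supremum of $|D_{a,\rho}g-\E_\rho g|$.

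\subsection{Regular scales}
If a function changes little over a long range of scales around $\rho$, then it is uniformly distributed in most cells of size $\rho$. Two such functions with different directions are almost independent. The following lemma makes this precise.

\begin{lemma}\label{reg}
Let $H\ge2$ be an integer, $\e=H^{-1/2}$, and $a_1\ne a_2$. For $l=1,2$, let $g_l$ be a real $(a_l,\rho)$-invariant function such that
\be\label{gap}
\|g_l\|_2\le B,\qquad \|D_{a_l,\rho/H}\,g_l-D_{a_l,H\rho}\,g_l\|_2\le\e B .
\ee
Then
\be\label{r1}
\|\osc_\rho g_l\|_2\le C_N\e B,
\ee
\be\label{r2}
\|\E_\rho(g_1g_2)-(\E_\rho g_1)(\E_\rho g_2)\|_1\le C_N\e B^2 .
\ee
\end{lemma}

\begin{proof}
We may take $\rho=1$. Let $Q=I\times J$ be a cell. On $I\times\bbr^n$ we have $g_l=\g_l(y-a_lx)$. Let $V_l$ be the image of $Q$ under the map $(x,y)\to y-a_lx$. Denote by $\bar\g_l$ the average of $\g_l$ over the cubes of $\D(1/H)$, and by $c_l$ the mean value of $\g_l$ over $V_l$. We put
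\[
\beta_l(Q)=\|\g_l\|_{L^2(V_l)},\qquad \om_l(Q)=\|\bar\g_l-c_l\|_{L^2(V_l)}+\e\beta_l(Q).
\]
We claim that
\be\label{sums}
\sum_Q\beta_l(Q)^2\le2^nB^2,\qquad \sum_Q\om_l(Q)^2\le C_N\e^2B^2 .
\ee
For a fixed $I$, the cubes $V_l$ overlap at most $2^n$ times, and this gives the first inequality. For the second, note that $\|\bar\g_l-c_l\|_{L^2(V_l)}$ is the distance from $\bar\g_l$ to the constants. By (\ref{gap}), it suffices to estimate this distance for the average $\g_l^*$ of $\g_l$ over the cubes of $\D(H)$. The function $\g_l^*$ is constant on $V_l$ unless $V_l$ meets the boundary of one of these cubes. The exceptional sets $V_l$ cover at most a fraction $C_N/H$ of each cube of $\D(H)$. So their contribution is at most $C_NB^2/H$, and (\ref{sums}) follows.

The map $(x,y)\to(y-a_1x,\,y-a_2x)$ takes $Q$ onto a parallelepiped $Z\subset V_1\times V_2$. The mean value of $g_1g_2$ over $Q$ is that of $\g_1\otimes\g_2$ over $Z$. In $L^2$, the function $\one_Z$ differs from its average over the cubes of side $1/H$ by at most $C_N\e$. Hence $\g_1\otimes\g_2$ can be replaced by $\bar\g_1\otimes\bar\g_2$ with an error $C_N\e\beta_1\beta_2$. Replacing then $\bar\g_l$ by $c_l$, we obtain on $Q$
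\[
|\E_1(g_1g_2)-c_1c_2|\le C_N(\om_1\beta_2+\om_2\beta_1).
\]
The same computation with one of the functions equal to $1$ gives $|\E_1g_l-c_l|\le C_N\om_l$. Also, the mean value of $\g_l$ over each unit cube of the grid in $V_l$ differs from $c_l$ by at most $\om_l$. Thus on $Q$ the functions in (\ref{r1}) and (\ref{r2}) are bounded by $C_N\om_l$ and $C_N(\om_1\beta_2+\om_2\beta_1)$, respectively. We sum over $Q$ and use (\ref{sums}).
\end{proof}

\subsection{The maximal inequality}

\begin{theorem}\label{block}
For every $N\ge2$ there is an integer $\Lam=\Lam_N\ge2$ such that
\be\label{bl}
\Big\|\max_{1\le a\le N}E_{a,\Lam^a}\one_F\Big\|_{3/2,\infty}\le C\,|F|^{2/3}
\ee
for all measurable $F\subset\bbr^{2n}$. The constant $C$ depends only on $n$.
\end{theorem}

\begin{proof}
We take $\Lam=H^{2H}$, where the integer $H=H(N,n)$ will be large, and write $\e=H^{-1/2}$. Let $U_1,\dots,U_N$ be disjoint sets whose union $U$ has finite measure. Put
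\[
g_a=E_{a,\Lam^a}\one_{U_a},\qquad X=\sum_{a=1}^Ng_a .
\]
Then $0\le g_a\le1$ and $\|X\|_1=|U|$. It suffices to prove that
\be\label{w3}
|\{X>r\}|\le C\,r^{-3}|U|,\qquad r>0 .
\ee
Indeed, given $U$, we choose the sets $U_a$ so that the maximum in (\ref{bl}) is attained on $U_a$ at the index $a$. The integral of the maximum over $U$ is then
\[
\intl_FX\le\intl_0^\infty\min(|F|,Cr^{-3}|U|)\,dr\le C|U|^{1/3}|F|^{2/3},
\]
and (\ref{bl}) follows from (\ref{kol}).

STEP 1. {\it Choice of scales.} We choose successively numbers $\rho_1,\dots,\rho_N$ of the form
\[
\rho_j=H^{2i+1}\Lam^j,\qquad 0\le i<H,
\]
so that $\Lam^j<\rho_j<\Lam^{j+1}$, and we set
\[
g_{a,0}=g_a,\qquad g_{a,j}=D_{a,\rho_j}g_a .
\]
At the $j$th stage consider the functions
\be\label{list}
g_a,\qquad g_{a,j-1},\qquad g_{a,j-1}^2\qquad(a>j).
\ee
They are $(a,\Lam^a)$-invariant, and the squares of their $L^2$-norms add up to at most $3|U|$. For a fixed $a$, the differences $D_{a,\rho/H}-D_{a,H\rho}$ corresponding to the $H$ admissible values of $\rho$ are mutually orthogonal projections. Hence one of these values, which we call $\rho_j$, is such that all functions (\ref{list}) satisfy (\ref{gap}) with $B^2=3|U|$. All side lengths involved are powers of $H$, so the grids are nested, and the functions (\ref{list}) are $(a,\rho_j)$-invariant. Thus Lemma \ref{reg} applies to them.

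From now on we write $\E_j$ for $\E_{\rho_j}$, and let $\E_0$ be the identity operator. Then $\E_j\E_l=\E_{\max(j,l)}$. We denote
\[
X_j=\E_jX,\qquad \Del_j=\E_j-\E_{j+1},\qquad q_j=\sum_{a=1}^N\E_{j+1}(\Del_jg_a)^2 .
\]
Here $\E_{j+1}(\,\cdot\,)^2$ means the average of the square. Orthogonality of martingale differences gives
\be\label{q}
\sum_{j<l}\E_lq_j\le\sum_a\E_l(g_a^2)\le X_l .
\ee
By (\ref{r1}), the functions $d_{a,j}=g_{a,j}-\E_jg_a$ satisfy
\be\label{d}
|d_{a,j}|\le1,\qquad \|d_{a,j}\|_2\le C_N\e|U|^{1/2}\qquad(a>j).
\ee
For the directions with short segments we have
\be\label{short}
\sum_{a\le j}\E_jg_a\le3^n,\qquad\text{in particular,}\quad X_N\le3^n .
\ee
Indeed, let $Q=I\times J$ be a cell of size $\rho_j$, and let $3J$ be the concentric cube with triple side. For $a\le j$ we have $E_{a,\Lam^a}\one_Q\le\one_{I\times3J}$. Hence $\int_Qg_a\le|U_a\cap(I\times3J)|$, and the sets $U_a$ are disjoint.

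STEP 2. {\it The conditional variance.} We show that for $0\le l\le N$,
\be\label{var}
\E_l(X-X_l)^2\le CX_l+e_l,\qquad e_l\ge0,\quad \|e_l\|_1\le C_N\e|U| .
\ee
Let $Y=\sum_a\E_ag_a$. Then $\Del_jY=\sum_{a\le j}\Del_jg_a$, so that
\[
\Del_jX=\Del_jY+\Del_jg_{j+1}+\sum_{a\ge j+2}\Del_jg_a,\qquad 0\le j<N .
\]
Let $a,b\ge j+2$ be distinct. The function $\E_{j+1}(\Del_jg_a\,\Del_jg_b)$ is the covariance of $\E_jg_a$ and $\E_jg_b$ on the cells of size $\rho_{j+1}$. By (\ref{d}), these two functions can be replaced by $g_{a,j}$ and $g_{b,j}$ with an error $C_N\e|U|$ in $L^1$. By (\ref{r2}), the resulting covariance also has $L^1$-norm at most $C_N\e|U|$. Therefore, up to a term of this size in $L^1$,
\[
\E_{j+1}(\Del_jX)^2\le3\,\E_{j+1}(\Del_jY)^2+3q_j .
\]
We apply $\E_l$ and sum over $j<l$. The terms $q_j$ are estimated by (\ref{q}). For the remaining ones, (\ref{short}) gives
\begin{align*}
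\sum_{j<l}\E_l(\Del_jY)^2&\le\E_l\Big(\sum_{a\le l}\E_ag_a\Big)^2\\
&\le2\sum_{b\le l}\E_l\Big(\E_bg_b\sum_{a\le b}\E_bg_a\Big)\le2\cdot3^nX_l .
\end{align*}
This proves (\ref{var}). Taking $l=N$ and using (\ref{short}), we obtain for large $H$
\be\label{l2}
\|X\|_2^2=\|X_N\|_2^2+\|X-X_N\|_2^2\le C|U| .
\ee

STEP 3. {\it Large jumps.} Let $s\ge3^n$, $0\le j<N$, and $C_2=4C_1+3$, where $C_1$ is the constant of Corollary \ref{lev}. We claim that
\be\label{jump}
|\{X_{j+1}\le s,\ X_j>C_2s\}|\le s^{-3}\int X_{j+1}\,q_j+C_N\e|U| .
\ee
In this step, all sums are taken over $a\ge j+2$, and $\osc$ refers to the size $\rho_{j+1}$. We put
\[
m_a=\E_{j+1}g_{a,j},\qquad \g_a=|g_{a,j}-m_a|,
\]
\[
e=\sum_a\big(2\,\E_{j+1}|d_{a,j}|+2\osc g_{a,j}+\osc(g_{a,j}^2)\big).
\]
By (\ref{r1}) and (\ref{d}), $\|e\|_2\le C_N\e|U|^{1/2}$.

Let $Q$ be a cell of size $\rho_{j+1}$. The functions $m_a$, $e$, $X_{j+1}$, $q_j$ are constant on $Q$, and $\g_a$ is there a function of $y-ax$ with values in $[0,1]$. Over each cube of $\D(\rho_{j+1})$ in the range of $y-ax$, the mean value of $\g_a$ is at most $2m_a+\osc g_{a,j}$. The mean value of $\g_a^2$ is at most
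\[
\E_{j+1}(g_{a,j}-m_a)^2+\osc(g_{a,j}^2)+2\osc g_{a,j} .
\]
Furthermore,
\[
m_a\le\E_{j+1}g_a+\E_{j+1}|d_{a,j}|,
\]
\[
\E_{j+1}(g_{a,j}-m_a)^2\le2\,\E_{j+1}(\Del_jg_a)^2+2\,\E_{j+1}|d_{a,j}| .
\]
Thus the functions $\g_a$ satisfy on $Q$ the assumptions of Theorem \ref{inc} with
\[
\mu=2X_{j+1}+e,\qquad v=2q_j+e .
\]

The set where $e>1$ or $\sum_a|d_{a,j}|>1$ has measure at most $C_N\e^2|U|$. At the other points with $X_{j+1}\le s$ we have $1+\mu\le4s$ and, by (\ref{short}),
\[
X_j\le3^n+1+\sum_a(\g_a+m_a+|d_{a,j}|)\le\sum_a\g_a+3s .
\]
So at these points $X_j>C_2s$ implies $\sum_a\g_a>4C_1s$. By Corollary \ref{lev}, the left-hand side of (\ref{jump}) does not exceed
\[
(4s)^{-3}\int(2X_{j+1}+e)(2q_j+e)+C_N\e^2|U| .
\]
Since $q_j\le X_{j+1}$ and $\|X_{j+1}\|_2^2\le C|U|$, the terms containing $e$ contribute at most $C_N\e|U|$. This gives (\ref{jump}).

STEP 4. {\it The stopping time.} For $s\ge3^n$ and $0\le j<N$, let
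\[
S_j=\{X_j>s,\ \ X_l\le s\ \text{ for all } l>j\}.
\]
These sets are disjoint, and $\E_j\one_{S_j}=\one_{S_j}$. They cover $\{X>s\}$, because $X_0=X$ and $X_N\le s$. If $X>(C_2+1)s$ at a point of $S_j$, then either $X-X_j>s$, or the point belongs to the set in (\ref{jump}).

In the first case we use (\ref{var}), the inequality $X_j\le X_j^2/s$ on $S_j$, and the inequality $\int_{S_j}X_j^2\le\int_{S_j}X^2$. They yield
\begin{align*}
\sum_j|S_j\cap\{X-X_j>s\}|&\le s^{-2}\sum_j\intl_{S_j}(CX_j+e_j)\\
&\le Cs^{-3}\|X\|_2^2+C_N\e|U| .
\end{align*}

In the second case we have to sum (\ref{jump}) over $j$. Put $X_l^*=\max_{l\le i\le N}X_i$ and $X_{N+1}^*=0$. The differences $X_l^*-X_{l+1}^*$ are non-negative and unchanged by $\E_l$, and $X_{j+1}\le\sum_{l>j}(X_l^*-X_{l+1}^*)$. By (\ref{q}) and Doob's inequality,
\[
\sum_j\int X_{j+1}\,q_j\le\sum_{l=1}^N\int(X_l^*-X_{l+1}^*)\,X_l\le\int(X_0^*)^2\le4\|X\|_2^2 .
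\]

Combining the two cases with (\ref{l2}), we arrive at
\[
|\{X>(C_2+1)s\}|\le Cs^{-3}|U|+C_N\e|U|,\qquad s\ge3^n .
\]
Since $X\le N$, only the values $s\le N$ matter. We choose $H$ so large that $C_N\e\le N^{-3}$; this choice does not depend on the sets $U_a$. Then (\ref{w3}) holds for $r\ge(C_2+1)3^n$. For smaller $r$ it follows from $\|X\|_1=|U|$.
\end{proof}

\section{Gauss-Weierstrass integrals}

Throughout this section, $n\ge1$ and $m\ge2$. With respect to the probability measure $h_t(z)\,dz$, the rows of $z$ are independent Gaussian vectors with covariance matrix $2t$.

\subsection{Unrestricted convergence}

\begin{theorem}\label{nik}
There is a compact set $F\subset\Ma$ of positive measure such that
\[
\liminf_{t\to0,\ t\in\p}(W_t\one_F)(z)=0\qquad\text{for every } z\in F .
\]
\end{theorem}

\begin{proof}
O. Nikodym \cite{Ni} constructed a subset of the unit square of measure $1$, through each point of which there passes a line containing no other point of the set; see also \cite{Gu}. Let $F_0$ be a compact part of this set of positive measure. We define $F$ by the conditions $(z_{1,1},z_{1,2})\in F_0$ and $|z|_\infty\le1$.

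Fix $z\in F$. Let $\om\in\bbr^2\subset\bbr^m$ be the direction of the line corresponding to $(z_{1,1},z_{1,2})$, and let $t=s\,\om\om'+\del I_m$ with $s,\del>0$. Then $(W_t\one_F)(z)$ does not exceed the measure of $F_0$ with respect to a planar Gaussian distribution centered at $(z_{1,1},z_{1,2})$. As $\del\to0$, this distribution converges weakly to a non-atomic measure on the line. Since $F_0$ is closed and meets the line at one point, $(W_t\one_F)(z)\to0$. As $s$ is arbitrarily small, the theorem follows.
\end{proof}

In particular, $\sup_{t\in\p}|W_tf|$ satisfies no weak type $(p,p)$ inequality with $p<\infty$, since such an inequality would imply (\ref{lim}) almost everywhere.

\subsection{Construction of the sequence}
Let $\Lam_N$ be the integers from Theorem \ref{block}. We choose positive numbers $\ell_2,\ell_3,\dots$ decreasing so fast that the quantities
\[
r_N=\frac{\ell_N}{N(N+1)},\qquad R_N=(N+1)\,\ell_N\Lam_N^N
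\]
satisfy $R_2\le1$ and $R_{N+1}\le r_N$. For $N\ge2$ and $1\le a\le N$, we set $L=\ell_N\Lam_N^a$, $w=\ell_N/N$, and
\be\label{tna}
t_{N,a}=\left[\begin{array}{ccc}L^2&aL^2&0\\ aL^2&a^2L^2+w^2&0\\ 0&0&w^2I_{m-2}\end{array}\right]\in\p .
\ee
Listed in the lexicographic order of $(N,a)$, these matrices form a sequence $t_j\to0$.

We write $z=[x,y,\om]$, where $x$ and $y$ are the first two columns; the block $\om$ is absent if $m=2$. Then
\[
\tr(t_{N,a}^{-1}z'z)=\frac{|x|^2}{L^2}+\frac{|y-ax|^2+\tr(\om'\om)}{w^2}.
\]
The corresponding convex body is
\[
K_{N,a}=\{z:\ |x|_\infty\le L,\ \ |y-ax|_\infty\le w,\ \ |\om|_\infty\le w\}.
\]
It contains the cube $|z|_\infty\le r_N$ and is contained in the cube $|z|_\infty\le R_N$. Let $(A_Kf)(z)$ denote the mean value of $f$ over $z+K$. For $f\ge0$, $t=t_{N,a}$, and $K=K_{N,a}$, comparison of the kernels gives
\be\label{cmp}
c\,A_Kf\le W_tf\le C\sum_{i=0}^\infty2^{nmi}\exp(-4^{i-2})\,A_{2^iK}f .
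\ee

\subsection{Convergence}

\begin{theorem}\label{pos}
For the sequence (\ref{tna}), the operator $W^*f=\sup_j|W_{t_j}f|$ is bounded from $L^{3/2,1}(\Ma)$ to $L^{3/2,\infty}(\Ma)$, and on $L^p(\Ma)$ for $3/2<p\le\infty$. If $f\in L^{3/2,1}+L^\infty$, in particular if $f\in L^p$ with $p>3/2$, then $W_{t_j}f\to f$ almost everywhere.
\end{theorem}

\begin{proof}
Let $\M_Nf=\max_aA_{K_{N,a}}|f|$ and $\M f=\sup_N\M_Nf$.

STEP 1. We show that, uniformly in $N$,
\be\label{mn}
|\{\M_N\one_F>\lam\}|\le C\lam^{-3/2}|F| .
\ee
By Theorem \ref{block}, a dilation, and Fubini's theorem in $\om$, this estimate holds for the operator $\max_aE_{a,2L}$, $L=\ell_N\Lam_N^a$, acting in $(x,y)$. It remains true if all the grids $\D(2L)$ are translated by a common vector. We average over this vector in a cube of side $2\ell_N\Lam_N^N$. The average of $E_{a,2L}f$ is
\[
(2L)^{-n}\intl_{\bbr^n}f(x+s,\,y+as,\,\om)\prod_{i=1}^n\Big(1-\frac{|s_i|}{2L}\Big)_+ds,
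\]
and the product is at least $2^{-n}$ for $|s|_\infty\le L$. We then average over the translations of $F$ in $(y,\om)$ by vectors with entries in $[-w,w]$; note that $w$ does not depend on $a$. The result is at least $2^{-n}A_{K_{N,a}}\one_F$. Since (\ref{kol}) is a norm, (\ref{mn}) follows.

STEP 2. We show that
\be\label{mm}
|\{\M\one_F>\lam\}|\le C\lam^{-3/2}|F| .
\ee
We may assume that $0<\lam<1$ and $|F|<\infty$. Put $d=nm$. Consider the maximal dyadic cubes $Q\subset\bbr^d$ in which the density of $F$ exceeds $4^{-d}\lam/2$. They cover almost all of $F$, their total measure is at most $C|F|/\lam$, and the density of $F$ in each of them is at most $2^{-d}\lam/2$. Let $F_N$ be the part of $F$ lying in the cubes with side in $(r_N,R_N]$. The sets $F_N$ are disjoint.

Let $z$ lie outside all the triple cubes $3Q$, and let $K=K_{N,a}$. Then $z+K$ meets no cube with side greater than $R_N$. The cubes with side at most $r_N$ which meet $z+K$ lie in $z+2K$. The part of $F$ contained in them therefore has measure at most $\lam|K|/2$. Hence
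\[
(A_K\one_F)(z)\le\lam/2+(\M_N\one_{F_N})(z).
\]
By (\ref{mn}), the measure in (\ref{mm}) is at most $C|F|/\lam+C\lam^{-3/2}\sum_N|F_N|$, as required.

STEP 3. By dilation, (\ref{mm}) holds with the same constant for the family $2^iK_{N,a}$ with a fixed $i$. So (\ref{cmp}) and (\ref{kol}) give $\|W^*\one_F\|_{3/2,\infty}\le C|F|^{2/3}$. Writing $|f|=\int_0^\infty\one_{\{|f|>s\}}\,ds$, we obtain (\ref{i1}). Marcinkiewicz interpolation with the trivial $L^\infty$ estimate gives boundedness on $L^p$, $p>3/2$ \cite[Chapter V]{SW}.

Convergence holds for continuous compactly supported functions, which are dense in $L^{3/2,1}$. By (\ref{i1}), it holds almost everywhere for all $f\in L^{3/2,1}$. If $f$ is bounded and $B$ is an open ball, then $f\one_B\in L^{3/2,1}$, and $W_t(f-f\one_B)\to0$ in $B$. This completes the proof.
\end{proof}

\subsection{Divergence}
The next example uses all denominators up to $\sqrt N$ at once. Each dyadic range of denominators gives an extremal set for the maximal inequality, and their contributions add up along the same lines.

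\begin{lemma}\label{ex}
For $N\ge3$ there is a function $f_N\ge0$ on $\bbt^2$ such that
\be\label{e1}
\|f_N\|_{3/2,\sigma}\le C\,N^{-2}(\log N)^{1/\sigma},\qquad 1\le\sigma\le\infty,
\ee
and
\be\label{e2}
\intl_0^1f_N(x,u+ax)\,dx\ge c\,N^{-2}\log N
\ee
whenever $a\in\{1,\dots,N\}$ and $\dist(u,\bbz)\le2/N$. Moreover, the set
\[
U_N=\bigcup_{a=1}^N\{(x,y)\in\bbt^2:\ \dist(y-ax,\bbz)\le1/(2N)\}
\]
has measure at least $1/2$.
\end{lemma}

\begin{proof}
For $1\le q\le\sqrt N$, let $I_q\subset\bbt$ be the set of $x$ such that $|x-j/q|\le N^{-2}$ for some $j$ coprime to $q$. Distinct fractions of this kind differ by at least $1/N$. Hence the sets $I_q$ are disjoint, and $|I_q|=2\varphi(q)N^{-2}$, where $\varphi$ is Euler's function. We put
\[
Z_q=\{(x,y):\ x\in I_q,\ \dist(y,q^{-1}\bbz)\le3/N\},\qquad f_N=\sum_{q\le\sqrt N}q^{-2}\one_{Z_q}.
\]
The sets $Z_q$ are disjoint and $|Z_q|\le12q^2N^{-3}$. Thus $f_N\le1$ and
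\[
|\{f_N>s\}|\le CN^{-3}\min(s^{-3/2},N^{3/2}),
\]
which gives (\ref{e1}).

If $|x-j/q|\le N^{-2}$, then $u+ax$ is within $3/N$ of $aj/q+\bbz$. So $(x,u+ax)\in Z_q$ for all $x\in I_q$. The integral in (\ref{e2}) therefore equals
\[
2N^{-2}\sum_{q\le\sqrt N}\varphi(q)q^{-2}\ge cN^{-2}\log N .
\]

Finally, $U_N$ is a union of $N$ sets of measure $1/N$ whose pairwise intersections have measure $1/N^2$. Hence $|U_N|\ge1-N(N-1)/(2N^2)\ge1/2$.
\end{proof}

\begin{theorem}\label{neg}
There is a function $f\ge0$ on $\Ma$, belonging to $L^1$ and to $L^{3/2,\sigma}$ for every $\sigma>1$, such that almost everywhere
\[
\limsup_{N\to\infty}\,\max_{1\le a\le N}A_{K_{N,a}}f=\infty,\qquad \limsup_{j\to\infty}W_{t_j}f=\infty .
\]
In particular, $f\in L^p$ for all $1\le p\le3/2$.
\end{theorem}

\begin{proof}
We use random translations, as in \cite{St1}. For $\nu\ge1$, let $N_\nu=2^{2^\nu}$ and $B_\nu=\{z:|z|_\infty\le\nu\}$. Let $\theta_\nu$ be independent uniformly distributed points of $\bbt^2$, and set
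\[
\pi_\nu(z)=\ell_{N_\nu}^{-1}(z_{1,1},z_{1,2})+\theta_\nu\in\bbt^2 .
\]
For each $z$, the events $\pi_\nu(z)\in U_{N_\nu}$ are independent and have probability at least $1/2$. By the Borel-Cantelli lemma and Fubini's theorem, we can fix the points $\theta_\nu$ so that, for almost all $z$, infinitely many of these events occur. We define
\[
f(z)=\sum_{\nu=1}^\infty\nu\,2^{-\nu}N_\nu^2\,f_{N_\nu}(\pi_\nu(z))\,\one_{B_\nu}(z).
\]
Since $\ell_N\le1$, the preimage in $B_\nu$ of a set $Z\subset\bbt^2$ has measure at most $(2\nu+1)^{nm}|Z|$. By (\ref{e1}), the $L^{3/2,\sigma}$-norm of the $\nu$th term is at most
\[
C\,\nu^{nm+1}\,2^{-\nu(1-1/\sigma)} .
\]
So the series converges in $L^{3/2,\sigma}$ for every $\sigma>1$. Taking $\sigma=3/2$ and applying H\"older's inequality on $B_\nu$, we see that it also converges in $L^1$.

Suppose that $\nu\ge|z|_\infty+1$ and $\pi_\nu(z)=(x_0,y_0)\in U_N$, where $N=N_\nu$. Choose $a$ with $\dist(y_0-ax_0,\bbz)\le1/(2N)$. The body $z+K_{N,a}$ lies in $B_\nu$. The map $\pi_\nu$ takes the uniform distribution on this body to the distribution of
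\[
(x_0+s,\ y_0+as+v),
\]
where $s$ and $v$ are independent and uniform in $|s|\le\Lam_N^a$ and $|v|\le1/N$. As $\Lam_N^a$ is an integer, $s$ runs over a whole number of periods. Now (\ref{e2}) gives
\[
(A_{K_{N,a}}f)(z)\ge c\,\nu\,2^{-\nu}\log N_\nu= c\,\nu\log 2 .
\]
This proves the first relation. The second follows from (\ref{cmp}).
\end{proof}

\section{Differentiation bases and the halo function}

We recall some terminology from \cite{Gu}. Let $\B$ be a translation invariant family of bounded open sets in $\bbr^2$ which contains sets of arbitrarily small diameter. It {\it differentiates} a function $f$ if, for almost all $z$, the mean value of $f$ over $R\in\B$ tends to $f(z)$ when $z\in R$ and the diameter of $R$ tends to zero. It is a {\it density basis} if it differentiates all characteristic functions. The maximal operator and the {\it halo function} of $\B$ are
\[
(M_\B f)(z)=\sup_{z\in R\in\B}\frac1{|R|}\intl_R|f|,\qquad
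\Phi(u)=\sup_{0<|F|<\infty}\frac{|\{M_\B\one_F>1/u\}|}{|F|},
\]
where $u>1$. For $0\le u\le1$ one puts $\Phi(u)=u$.

\begin{theorem}\label{halo}
There is a translation invariant density basis $\B$ of rectangles in $\bbr^2$ with the following properties.

\noindent{\rm (i)} The operator $M_\B$ is bounded on $L^p$ if and only if $p>3/2$. The basis differentiates $L^p$ if and only if $p>3/2$.

\noindent{\rm (ii)} The halo function satisfies $c\,u^{3/2}\le\Phi(u)\le C\,u^{3/2}$ for $u>1$.

\noindent{\rm (iii)} There is a function $f\ge0$ with $\int\Phi(f)<\infty$ whose mean values over $R\ni z$, $R\in\B$, have infinite upper limit for almost all $z$ as $R$ shrinks to $z$.
\end{theorem}

\begin{proof}
We take $n=1$ and $m=2$, so that the bodies $K=K_{N,a}$ are parallelograms. By John's theorem there is an ellipse $E$, centered at the origin, with $E\subset K\subset\sqrt2E$. The rectangle $R$ circumscribed about $\sqrt2E$, with sides parallel to its axes, satisfies $K\subset R\subset2K$. Let $\B$ consist of all translates of the interiors of these rectangles.

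If $z\in z_0+R$, then $z_0+R\subset z+4K$. Thus for $f\ge0$,
\be\label{rect}
\tfrac14A_Kf\le A_Rf,\qquad M_\B f\le16\sup_{N,a}A_{4K_{N,a}}f .
\ee
By (\ref{mm}) and a dilation, $\Phi(u)\le Cu^{3/2}$. As in Step 3 of the proof of Theorem \ref{pos}, it follows that $M_\B$ is bounded on $L^p$ for $p>3/2$, and that $\B$ differentiates $L^{3/2,1}+L^\infty$. In particular, $\B$ is a density basis.

The function from Theorem \ref{neg} belongs to $L^1\cap L^{3/2}$, so $\Phi(f)$ is integrable. Together with (\ref{rect}), this proves (iii) and the remaining part of (i).

For the lower bound in (ii), let $N\ge3$ and consider the set $Z_1$ from the proof of Lemma \ref{ex}. We extend it periodically and dilate by $\ell_N$. The resulting set $F$ has density at most $12N^{-3}$. As in the proof of Theorem \ref{neg}, $\M_N\one_F\ge2N^{-2}$ on a periodic set of density at least $1/2$. Intersecting $F$ with large squares and using (\ref{rect}), we get $\Phi(4N^2)\ge N^3/24$. Since $\Phi$ is non-decreasing and $\Phi(u)\ge1$ for $u>1$, the proof is complete.
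\end{proof}

\begin{remark}\label{open}
Several questions remain open. We do not know which other numbers occur as critical exponents of sequences in $\p$. In particular, is $3/2$ the largest finite one for $m=2$, that is, does every translation invariant density basis of convex sets in the plane differentiate $L^p$ for $p>3/2$? For $m\ge3$ one may expect other exponents, coming from incidence geometry in higher dimensions. Finally, our construction depends on assigning very different lengths to different directions. It does not apply to dilation invariant families, for which we do not know whether an intermediate exponent can occur when $m\ge3$.
\end{remark}

\end{document}
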